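\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb}

\DeclareMathOperator{\ov}{ov}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\UU}{\mathcal U}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\ta}{\mathbf a}
\newcommand{\tb}{\mathbf b}
\newcommand{\tc}{\mathbf c}

\begin{document}

\title{Almost all commutator words are non-concise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F10; Secondary 20E10, 20F06, 20F67, 20P05}
\keywords{Concise words; Verbal subgroups; Random laws; Small cancellation}

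\begin{abstract}
Philip Hall proved that the words lying outside the derived subgroup $F'$ of a free
group $F$ are concise, and conjectured that all words are. We prove that, if $F$ has
finite rank at least $2$, then the conjecture fails for almost every word of $F'$.
More precisely, for almost every $\omega\in F'$ there is a two-generator torsion-free
group in which $\omega$ has exactly one non-trivial value. It follows from the
construction that a random commutator law does not force virtual solubility. The proof
is an iterated small cancellation argument which needs no large powers in the relators:
each family of relators is analysed one step before it is imposed. We also show that
almost every word of $F'$ is concise in residually finite groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be the free group on $x_1,\ldots,x_r$, where $r\ge2$ is fixed throughout the
paper. Given a word $\omega\in F$ and a group $G$, we write $G_\omega$ for the set of
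values of $\omega$ in $G$, and $\omega(G)$ for the {\em verbal subgroup} that they
generate. The word is {\em concise} if $\omega(G)$ is finite whenever $G_\omega$ is. By
a {\em commutator word} we mean any element of $F'$.

Philip Hall conjectured that all words are concise, and proved it for words outside
$F'$, see \cite{TS}. So the problem is about commutator words, and many of these are now
known to be concise. Wilson \cite{Wil} settled the case of outer commutator words,
Fern\'andez-Alcober and Morigi \cite{FM} obtained a bound for $|\omega(G)|$ that is
uniform over all of them, and Fern\'andez-Alcober and Pintonello \cite{FP} showed that
they remain concise when non-commutator words in disjoint variables are substituted into
them. In the opposite direction, Ivanov \cite{Iva} disproved the conjecture, and
Ol'shanskii gave another counterexample (see \cite[\S39]{Ols} and \cite{PS}). Their
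words are assembled from large powers, in such a way that the methods developed for the
Burnside problem apply.

Both kinds of results concern words of a very special shape. They leave open whether
Hall's conjecture is true with rare exceptions, or false with rare exceptions. Our main
result shows that the second alternative holds. Let us say that {\em almost all}
commutator words have a property if, among the elements of $F'$ of length at most $l$,
the proportion without it is $O(l^{-c})$ for every $c>0$.

\begin{thmA}
Almost all commutator words are non-concise.
\end{thmA}

Thus, in the statistical sense, Hall's theorem on non-commutator words is the whole
truth. Theorem A is a consequence of the following construction. A {\em string} is a
finite sequence of letters $x_i^{\pm1}$, not necessarily reduced. Being {\em typical} is
a combinatorial condition on a string, given in Definition \ref{typical}, which a random
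string satisfies with overwhelming probability.

\begin{thmB}
There exists $n_0=n_0(r)$ with the following property. If $\omega\in F'$ is represented
by a typical string of length $n\ge n_0$, then there is a two-generator group $G$, with a
central element $z$ of infinite order, such that:
\begin{enumerate}
\item $G_\omega=\{1,z\}$.
\item The group $G/\langle z\rangle$ is torsion-free and non-abelian, and all its
virtually soluble subgroups are abelian.
\end{enumerate}
\end{thmB}

Since $\omega$ is a law in $G/\langle z\rangle$, this is also a result about varieties:
almost every commutator law holds in a two-generator torsion-free group that is not
virtually soluble. Residually finite groups behave in the opposite way, and we show in an
appendix that almost all commutator words are concise in that class. We do not decide
whether {\em all} words are concise in residually finite groups, nor whether particular
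words, such as the Engel words, are concise.

As in the examples of Ivanov and Ol'shanskii, the group $G$ is obtained by declaring more
and more values of $\omega$ to be equal to $z$. To control the process we use the
geometric small cancellation theory of Delzant and Gromov \cite{DG}, in the form given by
Coulon \cite{Cou1,Cou2}. There are two difficulties.

The first is that the values of $\omega$ must satisfy a small cancellation condition,
with the same constants in infinitely many hyperbolic groups. For a single group there
are related results. Kapovich \cite{Kap} shows that small cancellation persists along the
automorphic orbit of a random word in a free group. Kharlampovich and Sklinos \cite{KS}
give finitely many words one of which has a small cancellation value at any given
non-commuting pair of a torsion-free hyperbolic group. We prove the statement that we
need for tuples whose displacement is large compared with the hyperbolicity constant.

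The second difficulty is the main one. In order to take a quotient one has to shrink the
space, and this makes small some tuples which have not been dealt with yet. In the
Burnside problem this is harmless, since a large power of an element of infinite order
follows a line at any scale. A random word has no such property. Our solution is to work
with a delay. The tuples in question are analysed while they are still large, the
resulting estimates are carried through one quotient, and only then is the relation
$\omega=z$ imposed on them.

Typical strings are introduced in Section \ref{blocks}, and their values in hyperbolic
groups are studied in Section \ref{axis}. That section uses an ultraproduct, so we obtain
no explicit value for $n_0$. Theorems A and B are proved in Section \ref{proofs}.

\section{The blocks of a typical string}
\label{blocks}

Let $S=\{x_1^{\pm1},\ldots,x_r^{\pm1}\}$. We extend a string $s_1\cdots s_n\in S^n$
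periodically, so that $s_i$ is defined for all $i\in\Z$. We always assume that $n$ is
large, and we put
\[
m=\lceil(\log n)^2\rceil,\qquad \kappa=\log\log\log n .
\]
A {\em $k$-block} is a set of the form $\{jk+1,\ldots,jk+k\}\subseteq\Z$, and its
{\em label} is $s_{jk+1}\cdots s_{jk+k}\in S^k$. The $k$-blocks are ordered in the
obvious way. A {\em run} is a set of $N$ consecutive $k$-blocks, where $m\le Nk\le n/10$.

Let $I$ and $I'$ be runs of $N$ $k$-blocks each. A set of pairs $(B,B')\in I\times I'$
is {\em orderly} if it is of one of the following types:
\begin{enumerate}
\item[(a)] {\em Increasing}: no two pairs satisfy $B_1<B_2$ and $B_1'>B_2'$.
\item[(b)] {\em Decreasing}: no two pairs satisfy $B_1<B_2$ and $B_1'<B_2'$.
\item[(c)] {\em Non-crossing}: $I=I'$, every pair satisfies $B<B'$, and no two pairs
satisfy $B_1<B_2<B_1'<B_2'$.
\end{enumerate}
A {\em matching} is an orderly set in which the entries of all the pairs are pairwise
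disjoint modulo $n$. The {\em density} of a subset of $S^k$ or of $S^k\times S^k$ is its
measure for the uniform distribution.

\begin{dfn}
\label{typical}
A string of length $n$ is {\em typical} if the following holds for all positive integers
$k,q\le\kappa$ and every $\RR\subseteq S^k\times S^k$ of density at most $8^{-q}$. A
matching between two runs of $N$ $k$-blocks, all of whose pairs have labels in $\RR$,
has fewer than $N/q$ pairs.
\end{dfn}

We call a set of strings {\em negligible} if its density in $S^n$ is $O(n^{-c})$ for every
$c>0$.

\begin{lem}
\label{generic}
The set of non-typical strings is negligible.
\end{lem}

\begin{proof}
A matching is determined by its type and by its sets of first and of second entries. So
there are at most $3\cdot4^N$ matchings between two given runs. For a random string, the
labels of the blocks in a matching are independent. Hence a given matching with at least
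$N/q$ pairs has all its labels in $\RR$ with probability at most $8^{-N}$. There are at
most $\kappa^2$ choices for $k$ and $q$, at most $2^{(2r)^{2\kappa}}\le n$ for $\RR$, and
at most $n^3$ for $N$ and the positions of the runs modulo $n$. Since $N\ge m/\kappa$, the
total probability is at most $3\kappa^2n^42^{-m/\kappa}$.
\end{proof}

Typicality will only be used in the following form.

\begin{lem}
\label{few}
Given $\theta>0$ and $D\ge1$, there is $\eta>0$ such that, for every $k$, all sufficiently
long typical strings have these properties:
\begin{enumerate}
\item If $\EE\subseteq S^k$ has density at most $\eta$, then at most $\theta N$ blocks in
a run of $N$ $k$-blocks have labels in $\EE$.
\item Let $\FF$ be an orderly set of pairs from two runs of $N$ $k$-blocks, with labels
in a set of density at most $\eta$. If the two blocks of each pair are disjoint modulo
$n$, and every block occurs in at most $D$ pairs, then $|\FF|\le\theta N$.
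\end{enumerate}
\end{lem}

\begin{proof}
Take an integer $q\ge8D/\theta$, and $\eta=8^{-q}$. In (ii), each pair meets at most $8D$
pairs of $\FF$ modulo $n$, so $\FF$ contains a matching of size at least $|\FF|/8D$. For
(i), group the blocks in question into consecutive pairs, and use $\RR=\EE\times\EE$.
\end{proof}

The next lemma allows us to pass from strings to commutator words.

\begin{lem}
\label{transfer}
Let $\mathcal N$ be a negligible set of strings. Then almost all commutator words are
represented by a string outside $\mathcal N$.
\end{lem}

\begin{proof}
Let $l$ be large and $l/2\le j\le l$. The simple random walk on $F$ has drift at least
$1/2$, so with probability at least $1/2$ it reaches length $j$ by time $4j$. Hence, for
some $n\in[j,4j]$, a random string of length $n$ represents an element of length $j$ with
probability at least $1/8j$. All elements of that length are equally likely. It follows
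that, for every $c$, only $O(l^{-c}(2r-1)^l)$ elements of $F$ of length at most $l$ have
no representative outside $\mathcal N$.

It remains to count the elements of $F'$. Consider the reduced words of length
$j=\lfloor l/2\rfloor-1$ that begin and end with $x_1$. By the Cauchy--Schwarz inequality,
a proportion at least $(2j+1)^{-r}$ of the pairs $(u,v)$ of such words satisfy $uF'=vF'$.
The corresponding words $ux_2v^{-1}x_2^{-1}$ are reduced and distinct, and lie in $F'$.
Their number is at least a constant multiple of $l^{-r}(2r-1)^l$.
\end{proof}

\section{The axis of a value of a typical word}
\label{axis}

From now on, $\omega$ is represented by a typical string $s_1\cdots s_n$, and
\[
L=(\log n)^{1/3}.
\]
Note that $\log m=o(L)$. We denote by $\delta$ the absolute constant of Theorem \ref{SC}
below, and by $X$ a proper geodesic $\delta$-hyperbolic space. We use freely the following
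standard facts (see \cite{BH,CDP}), in which the implied constants are absolute.
\begin{enumerate}
\item[(H1)] If the ends of a geodesic segment lie within $t$ of a geodesic $Y$, then,
after deleting a length $t+O(1)$ at each end, the segment lies within $O(1)$ of $Y$.
\item[(H2)] A union of geodesics between $N$ given points can be mapped to a finite real
tree, changing distances by $O(\log N)$.
\item[(H3)] Suppose that points $q_j$, $j\in\Z$, have Gromov products
$(q_{j-1}|q_{j+1})_{q_j}\le t$, and that every $d(q_j,q_{j+1})$ exceeds a suitable
absolute multiple of $t+1$. Then they lie, in order, within $t+O(1)$ of a geodesic line.
\end{enumerate}
The {\em overlap} $\ov(Y,Y')$ of two geodesic lines is the diameter of the nearest point
projection of $Y'$ to $Y$. Up to $O(1)$, it is the length along which the lines stay
within $O(1)$ of each other. In particular, it is symmetric up to $O(1)$.

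Let $G$ be a torsion-free group acting properly and cocompactly on $X$ by isometries. Then
$G$ is hyperbolic, and the centralizers of its non-trivial elements are cyclic and
malnormal. An {\em axis} of $g\ne1$ is any geodesic line joining the two fixed points of
$g$ at infinity. Our statements about axes apply to all choices of them.

\begin{lem}
\label{commute}
There are absolute constants $b,C\ge1$ with the following property. Let $A>0$, and suppose
that:
\begin{enumerate}
\item[$(*)$] Two elements of $G$ commute whenever there are two points, at distance at
least $A$, that both elements move by at most $b$.
\end{enumerate}
Then, for all $t\ge1$, two elements commute whenever there are two points, at distance at
least $Ct+A$, that both elements move by at most $t$.
\end{lem}

\begin{proof}
Let $g$ and $h$ move the ends of a geodesic by at most $t$. Away from a length $O(t)$ at
each end, each of them acts on this geodesic as a translation by $O(t)$, up to an error
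$O(1)$. Therefore $u=[g,h]$, $u^g$ and $u^h$ move by $O(1)$ all points of the geodesic,
except for a length $O(t)$ at each end. For suitable $b$ and $C$, condition $(*)$ shows
that $u$ commutes with $u^g$ and $u^h$. If $u\ne1$, then $g$ and $h$ lie in the cyclic
group $C_G(u)$, which is absurd.
\end{proof}

We fix an absolute constant $A$, whose value is given in Lemma \ref{admissible}.

\begin{dfn}
A pair $(G,X)$ as above is {\em admissible} if it satisfies $(*)$. The {\em energy} of a
tuple $\ta=(a_1,\ldots,a_r)\in G^r$ is
\[
E(\ta)=\inf_{p\in X}\ \max_{1\le e\le r} d(p,a_ep).
\]
The tuple is {\em non-abelian} if two of its entries do not commute, and it is {\em large}
if, in addition, $E(\ta)\ge L$. We write $\ta\sim\tb$ if $\tb$ is the conjugate of $\ta$
by a power of $\omega(\ta)$.
\end{dfn}

If $(G,X)$ is admissible and $\ta$ is non-abelian, then by Lemma \ref{commute} the infimum
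is attained at some point $o$, which we call the {\em base point} of $\ta$. For $i\in\Z$ we
define $h_i=h_i(\ta)$ and $p_i$ by
\[
h_0=1,\qquad h_i=h_{i-1}s_i(\ta),\qquad p_i=h_io .
\]
Thus $h_{i+n}=\omega(\ta)h_i$. If $\omega(\ta)\ne1$, then $Y_\ta$ denotes an axis of
$\omega(\ta)$.

\begin{prop}
\label{key}
If $n$ is large enough, the following hold for every admissible pair $(G,X)$ and every
large tuple $\ta$, with $E=E(\ta)$.
\begin{enumerate}
\item If $|i-j|\ge m$, then $d(p_i,p_j)\ge|i-j|E/L$. In particular $\omega(\ta)\neq1$. The
Hausdorff distance between $\{p_i\mid i\in\Z\}$ and $Y_\ta$ is at most $mE$.
\item There is a geodesic segment $\sigma$ of length at least $E/L$, lying within $LE$ of
$o$, with this property. For each $e=1,\ldots,r$, among any $3m$ consecutive integers there
is an $i$ such that $h_i\sigma$ and $h_ia_e\sigma$ lie within $L$ of $Y_\ta$.
\item Let $\tb$ be another large tuple, and suppose that both energies are at most
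$\sqrt n$. If $\ov(Y_\ta,Y_\tb)\ge m^2\max\{E(\ta),E(\tb)\}$, then $\ta\sim\tb$.
\end{enumerate}
\end{prop}

The rest of this section is devoted to the proof. Suppose that, for each $n$ in an infinite
set, we are given a typical string, an admissible pair and a large tuple $\ta$ (and, for
(iii), a tuple $\tb$). Let $\UU$ be a non-principal ultrafilter on this set. It suffices to
prove that the conclusions hold for {\em most} $n$, meaning for all $n$ in a member of
$\UU$.

We omit $n$ from the notation. Limits and the symbol $o(\cdot)$ refer to $\UU$, except in
Lemma \ref{walk}. The constants that we introduce may depend on the given sequence, but not
on $n$. Our arguments apply to every sequence of choices of indices or blocks, so the
estimates are uniform in those choices.

Let $G^*$ be the ultraproduct of the groups $G$. It is torsion-free, and commutation is
transitive on its non-trivial elements; in particular, roots are unique. Since
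$E\to\infty$, the ultralimit $T$ of the pointed spaces $(X,d/E,o)$ is a real tree. The
subgroup $\Gamma$ of all $g\in G^*$ with $d(o,go)/E$ bounded acts on $T$, and it contains
the non-abelian group $H=\langle a_1,\ldots,a_r\rangle$. By Lemma \ref{commute},
\begin{equation}
\label{tree}
\text{if $g,h\in\Gamma$ move $p,q\in T$ by at most $t$, and $d(p,q)>Ct$, then $[g,h]=1$.}
\end{equation}
Let $T_H$ be the union of the axes in $T$ of the hyperbolic elements of $H$. We write
$|\tau|$ for the length of a segment $\tau$.

\begin{lem}
\label{rigid}
The group $H$ is non-amenable and contains hyperbolic elements with disjoint axes. The set
$T_H$ is a subtree, and each of its segments lies in one such axis. Moreover, there is a
segment $\sigma_0\subseteq T_H$ such that, for every segment $\tau$ of $T$, the set
\[
\Omega(\tau)=\{g\in\Gamma\mid g\sigma_0\subseteq\tau\}
\]
has at most $2|\tau|+2$ elements.
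\end{lem}

\begin{proof}
By the definition of energy, $H$ fixes no point of $T$. If it preserved an end or a pair of
ends, then the elements $a_e^2$ would have bounded displacement along a ray. They would
commute by (\ref{tree}), and $H$ would be abelian. So the action is irreducible, and the
first two sentences are standard; see \cite[\S\S2--3]{CM} and \cite[\S4]{Pau}.

Let $g_1,g_2\in H$ be hyperbolic with disjoint axes, and let $t\ge1$ bound their
translation lengths. Choose $\sigma_0$ containing a segment of length greater than $Ct$ of
each axis. Suppose that $g,g'\in\Omega(\tau)$ place $\sigma_0$ in $\tau$ with the same
orientation, and with initial points at distance at most $1$. Then $g^{-1}g'$ moves every
point of $\sigma_0$ by at most $1$. By (\ref{tree}) it commutes with $g_1$ and $g_2$, so it
is trivial. The bound follows.
\end{proof}

For $u\in S^k$, let $\gamma_u$ be the segment $[o,u(\ta)o]$ of $T$. Part (ii) of the next
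lemma is in the spirit of the matching estimates of Maher and Sisto \cite{MS}.

\begin{lem}
\label{walk}
There is $\ell>0$ such that the following hold as $k\to\infty$, for all $\varepsilon,M>0$
and every segment $\sigma\subseteq T_H$.
\begin{enumerate}
\item Call $u\in S^k$ {\em $(\varepsilon,\sigma)$-good} if
$\bigl||\gamma_u|-\ell k\bigr|\le\varepsilon k$, and every subsegment of $\gamma_u$ of
length $\varepsilon k/3$ contains $v(\ta)\sigma$ for some prefix $v$ of $u$. Then the
density of the good strings tends to $1$.
\item The density of the $u\in S^k$ such that $|\gamma_u\cap g\tau|\ge\varepsilon k$ for
some $g\in\Gamma$ tends to $0$, uniformly over all segments $\tau$ with $|\tau|\le Mk$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take independent uniform letters $u_i\in S$ for $i\in\Z$, and put $g_0=1$ and
$g_i=g_{i-1}u_i(\ta)$. We apply \cite[Theorems 1.1 and 1.2]{MT} to the non-elementary
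action of $H$ on the convex hull of $Ho$, which is separable. They say that, almost surely,
$d(o,g_io)/|i|$ tends to a constant $\ell>0$ and $g_io$ converges to ends $\xi_\pm$ as
$i\to\pm\infty$, and that the law of these ends has no atoms. Being independent, the ends
are almost surely distinct, and span a line $\lambda$.

We claim that $\sigma\subseteq\lambda$ with positive probability. Choose a string $v$ such
that $\sigma$ lies in the axis of $g=v(\ta)$. For large $N$, the line from $g^{-N}\xi_-$ to
$g^N\xi_+$ contains $\sigma$ with probability at least $1/2$. Conditioning on the event
that the letters on each side of the origin spell $v^N$ proves the claim.

By the ergodic theorem, the set of $i\ge0$ with $g_i\sigma\subseteq\lambda$ almost surely
has a positive asymptotic density. So its gaps in $[0,k]$ are $o(k)$. On the other hand,
the walk has bounded steps and $T$ is a tree. Hence $g_io$ lies within $o(i)$ of the point
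at distance $\ell i$ on the ray $[o,\xi_+)$, and this ray eventually coincides with
$\lambda$. It follows that, almost surely, $u_1\cdots u_k$ is good for all large $k$.

(ii) Let $u$ be $(\varepsilon,\sigma_0)$-good and $|\gamma_u\cap g\tau|\ge\varepsilon k$.
The two outer thirds of the intersection contain translates $v(\ta)\sigma_0$ and
$(vv')(\ta)\sigma_0$, where $vv'$ is a prefix of $u$. Each letter moves $o$ by at most $1$,
so $v'$ has length at least $\varepsilon k/4$ if $k$ is large. Also $v'(\ta)$ lies in
$\Omega(\tau)^{-1}\Omega(\tau)$, a set with at most $(2Mk+2)^2$ elements which does not
depend on $g$. As $H$ is non-amenable, Kesten's theorem \cite{Kes} gives $\alpha<1$ such
that a random string of length $j$ takes any given value with probability at most
$\alpha^j$. So the good strings in question have density at most
$k^2(2Mk+2)^2\alpha^{\varepsilon k/4}$.
\end{proof}

In particular, the density of
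\[
\RR(k,\varepsilon)=\{(u,u')\in S^k\times S^k\mid
|\gamma_u\cap g\gamma_{u'}|\ge\varepsilon k\ \text{for some $g\in\Gamma$}\}
\]
tends to $0$ as $k\to\infty$. For a block $B=\{t+1,\ldots,t+k\}$, let $[B]$ be a geodesic
from $p_t$ to $p_{t+k}$. If $B$ has label $u$, then $h_t^{-1}[B]$ converges to $\gamma_u$.
So if $[B]$ and a $G$-translate of $[B']$ stay within $o(E)$ of each other along a length
$\varepsilon kE-o(E)$, then the pair $(B,B')$ has its labels in $\RR(k,\varepsilon)$, for
most $n$.

By a {\em window} we mean an interval $[jm,jm+m]$, with $j\in\Z$. We identify each segment
of $T$ with a sequence of geodesic segments of the spaces $X$ that converges to it.

\begin{lem}
\label{tiles}
The following hold for most $n$.
\begin{enumerate}
\item If $|i-j|\ge m$, then $d(p_i,p_j)=(\ell+o(1))|i-j|E$. The Hausdorff distance between
$\{p_i\}$ and $Y=Y_\ta$ is $o(mE)$.
\item Fix $k$. Then one can assign subsegments of $Y$, called {\em tiles}, to some of the
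$k$-blocks, in such a way that the tile of $B$ lies within $o(E)$ of $[B]$, and the tiles
have disjoint interiors and appear in the order of their blocks. The tiles of the blocks in
a window $[jm,jm+m]$ cover all but $o(mE)$ of the part of $Y$ between the projections of
$p_{jm}$ and $p_{jm+m}$.
\item For every segment $\sigma\subseteq T_H$ there is $c>0$ such that each window contains
at least $cm$ indices $i$ for which the segments $h_i\sigma$ lie within $o(E)$ of
subsegments of $Y$ with pairwise disjoint interiors.
\end{enumerate}
\end{lem}

\begin{proof}
Consider $N$ consecutive $k$-blocks, with $Nk\le2m$. By (H2), we may regard the
concatenation of their geodesics as a path in a tree, at the cost of an error
$O(\log m)=o(E)$ in each distance. Call {\em height} the distance to the initial point.
Pair each instant at which the height is increasing with the first later instant, if there
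is one, at which it returns to the same value. Paired instants correspond to the same point
of the tree and belong to different blocks, and the pairing is non-crossing. Apart from
finitely many instants, the unpaired ones form at most one interval in each block, and they
trace out in order the geodesic between the ends of the path.

(i) Fix $\varepsilon>0$, let $k$ be large, and apply this to the run of all blocks in an
interval $[i,i+2m]$. The pairs of blocks that contain paired instants form a non-crossing
set, so there are at most $2N$ of them. Those paired along a length less than
$\varepsilon kE$ account for a length $O(\varepsilon mE)$. The others have labels in
$\RR(k,\varepsilon)$, and each block occurs in at most $2/\varepsilon$ of them. By Lemma
\ref{few}(ii) their number is at most $\varepsilon N$, so they also account for a length
$O(\varepsilon mE)$.

By Lemmas \ref{walk}(i) and \ref{few}(i), all but $\varepsilon N$ of the geodesics $[B]$
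have length $(\ell+O(\varepsilon))kE$. Hence $d(p_i,p_{i+2m})\ge2\ell mE-O(\varepsilon mE)$,
whereas $d(p_j,p_{j'})\le\ell|j-j'|E+O(\varepsilon mE)$ for all $j,j'\in[i,i+2m]$. As
$\varepsilon$ is arbitrary, the triangle inequality yields
\[
d(p_i,p_j)=\ell|i-j|E+o(mE)\qquad\text{whenever $|i-j|\le2m$.}
\]
Now (H3) applies to the points $p_{jm}$, with $t=o(mE)$. Since $\omega(\ta)p_i=p_{i+n}$,
the resulting line is an axis of $\omega(\ta)$, and (i) follows.

(ii) Apply the first paragraph to the blocks in a window. The geodesic between the ends of
the path is the union of the unpaired intervals. By (i) and (H1), after deleting a length
$o(mE)$ at each end, it runs along $Y$. The tiles are the subsegments of $Y$ that
correspond to what remains of these intervals.

(iii) Let $\varepsilon=\ell/10$, and let $k$ be large. The tiles of a window have total
length $(\ell-o(1))mE$, and each has length at most $kE+o(E)$. Discard those shorter than
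$\varepsilon kE$, and those whose label is not $(\varepsilon,\sigma)$-good. By Lemma
\ref{few}(i), at least $\ell m/4k$ tiles remain. By the definition of a good string, each
of them provides an index $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Part (i) follows from Lemma \ref{tiles}(i), since $L\to\infty$.

For (ii), take a non-degenerate segment $\sigma\subseteq T_H$. The convex hull of
$\sigma\cup a_e\sigma$ is a finite tree. If we replace $\sigma$ with a suitable
non-degenerate subsegment, then $\sigma$ and $a_e\sigma$ each lie in an edge of this tree,
and so they lie in a common segment $\sigma_e\subseteq T_H$. We do this for
$e=1,\ldots,r$ in turn, and apply Lemma \ref{tiles}(iii) to each $\sigma_e$. By (H1), the
middle third of $\sigma$ has the required property.

For (iii), we use primes for the objects attached to $\tb$. We may assume that $E\le E'$,
and we distinguish two cases.

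\smallskip
{\em Case 1: the ratio $E'/E$ tends to infinity.} We show that this is impossible. Apply
Lemma \ref{tiles}(iii) to $\tb$ and a non-degenerate segment, in a window whose part of
$Y'$ runs along $Y$. Take middle thirds of the resulting translates, and keep only those
with the more frequent orientation. For some $c>0$, we get subsegments
$J_1<\cdots<J_{2t}$ of $Y$, with $t\ge cm$, whose lengths and mutual distances are at least
$cE'$. They lie in a segment of length $2mE'$. Furthermore, some element of $G$ carries
$J_{2j}$ to within $O(1)$ of $J_{2j-1}$, preserving the orientation.

The tiles of $Y$ that meet these segments come from a run of $N$ $k$-blocks, with
$NkE\le MmE'$ for a constant $M$ independent of $k$. (The condition $Nk\le n/10$ holds
because $E'\le\sqrt n$.) They cover the segments except for a total length $o(mE')$, and no
tile meets two segments. Superimpose the tiling of $J_{2j}$ on that of $J_{2j-1}$, for all
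$j$. We obtain at most $N$ pieces, each of length at most $2kE$, and of total length at
least $c^2NkE/2M$. So for some $\varepsilon>0$ independent of $k$, more than
$\varepsilon N$ pieces have length at least $\varepsilon kE$. They define an increasing set
of pairs of distinct blocks with labels in $\RR(k,\varepsilon)$, in which each block occurs
at most $2/\varepsilon$ times. For large $k$, this contradicts Lemma \ref{few}(ii).

\smallskip
{\em Case 2: the ratio $E'/E$ is bounded.} Choose subsegments $J\subseteq Y$ and
$J'\subseteq Y'$ of length $mE$, within $O(1)$ of each other. By Lemma \ref{tiles}(ii) with
$k=1$, some $p_i$ is within $3E'$ of some $p'_{i'}$. Hence there is $f\in G^*$ with
$d(o,fo')/E$ bounded. For $u'\in S^k$, let $\tau_{u'}\subseteq T$ be the limit of
$f[o',u'(\tb)o']$. Define $\RR'(k,\varepsilon)$ in the same way as $\RR(k,\varepsilon)$,
with $\tau_{u'}$ in place of $\gamma_{u'}$. By Lemma \ref{walk}(ii), its density tends
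to $0$.

The tiles meeting $J$ and $J'$ come from two runs of $N\le Mm/k$ blocks, with $M$
independent of $k$. Superimposing the two tilings cuts all but $o(mE)$ of $J$ into at most
$2N$ pieces. If $\varepsilon=1/8M$, then at least $m/4k$ of them have length at least
$\varepsilon kE$. These define an increasing or decreasing set of pairs $(B,B')$ with
labels in $\RR'(k,\varepsilon)$, and the number of occurrences of a block is bounded
independently of $k$. By both parts of Lemma \ref{few}, we can fix $k$ so large that, for
at least half of the pairs,
\begin{equation}
\label{diagonal}
\text{$B$ and $B'$ meet modulo $n$, and the label of $B$ is $(\varepsilon,\sigma_0)$-good.}
\end{equation}
The runs are short compared with $n$, so there is a single $j\in\Z$ such that $B+jn$ meets
$B'$ for all these pairs. Put $f_i=h_i^{-1}h'_{i+jn}$. Then
\begin{equation}
\label{states}
f_0=\omega(\tb)^j,\qquad f_i=s_i(\ta)^{-1}f_{i-1}\,s_i(\tb).
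\end{equation}

Take any sequence of pairs satisfying (\ref{diagonal}), with first elements $t+1$, $t'+1$
and labels $u$, $u'$. Then $g=h_t^{-1}h'_{t'}f^{-1}$ lies in $\Gamma$, and
$|\gamma_u\cap g\tau_{u'}|\ge\varepsilon k$. Hence $g^{-1}v(\ta)\in\Omega(\tau_{u'})$ for
some prefix $v$ of $u$. By Lemma \ref{rigid} there are only finitely many possibilities for
$g$, and so also for the elements $f_i$ with $i\in B\cap(B'-jn)$. Thus there are a finite
set $\Phi\subseteq G^*$ and $c>0$ such that, for most $n$,
\begin{equation}
\label{visits}
\text{$f_i\in\Phi$ for at least $cm$ indices $i$ in an interval of length $Mm$.}
\end{equation}
Here the elements of $\Phi$ are identified with their $n$th coordinates.

Let $F$ act on the set $G^*$ by $g\cdot v=v(\ta)^{-1}g\,v(\tb)$. By (\ref{states}), the
$f_i$ follow the letters of our string under this action. An element with finite orbit
conjugates a power of each $b_e$ to the same power of $a_e$, so it is fixed by $F$, by
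uniqueness of roots. If some $f_i$ is such an element, then $f_0$ is fixed as well. This
means that $\ta\sim\tb$, as desired.

We may therefore assume that all elements of $\Phi$ have infinite orbits. For the simple
random walk on an infinite orbit, the probability of being at a given point tends to $0$
with time. So, for a random $u\in S^K$, the expected number of pairs $1\le t<t'\le K$ for
which $\Phi\cdot u_{t+1}\cdots u_{t'}$ meets $\Phi$, divided by $K^2$, tends to $0$ as
$K\to\infty$. Fix $\theta>0$. By Markov's inequality, the set $\EE$ of strings with at
least $\theta^2K^2/4$ such pairs has density tending to $0$. For large $K$, a $K$-block with
label outside $\EE$ contains fewer than $\theta K$ indices $i$ with $f_i\in\Phi$. By Lemma
\ref{few}(i), the interval in (\ref{visits}) contains at most $3\theta Mm$ such indices.
This is a contradiction if $\theta$ is small.
\end{proof}

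\section{Proof of Theorems A and B}
\label{proofs}

We begin by recalling the cone-off construction; see \cite[\S\S4--6]{Cou1}. Let $X$ be a
$\delta'$-hyperbolic space. The {\em cylinder} of a loxodromic isometry is a subset of $X$
that depends only on its pair of fixed points at infinity. It is strongly quasi-convex in
the sense of \cite{Cou1}, and lies at Hausdorff distance $O(\delta')$ from any axis. Given
a family of cylinders, the {\em cone-off} $(\dot X,\dot d)$ is the length space obtained by
attaching a hyperbolic cone of radius $\rho$ along each of them. The apices are at distance
$\rho$ from $X$, and a path can only leave a cone through its cylinder. For $p,q\in X$ we
have $\dot d(p,q)\le d(p,q)$, and
\begin{equation}
\label{sinh}
d(p,q)\le\pi\sinh\bigl(\dot d(p,q)/2\bigr)\qquad\text{if $\dot d(p,q)<2\rho$.}
\end{equation}
We need the following case of the small cancellation theorem
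\cite[\S6]{Cou1}, \cite[Theorem 4.8]{Cou2}.

\begin{thm}
\label{SC}
There are absolute constants $\delta_0,\delta,\Delta_0,\rho_0>0$ with the following
property. Let $G$ act by isometries on a $\delta'$-hyperbolic geodesic space $X$, where
$\delta'\le\delta_0$, and let $\rho\ge\rho_0$. Consider a $G$-invariant family of pairs
$(R,Z)$, where $Z$ is a cylinder and $R$ is a normal subgroup of its stabilizer acting
cocompactly on it. Suppose that the $5\delta'$-neighbourhoods of the cylinders of distinct
pairs intersect in diameter at most $\Delta_0$, and that the non-trivial elements of each
$R$ move all points by at least $10\pi\sinh\rho$. Let $K$ be generated by the subgroups
$R$, and put $\bar X=\dot X/K$. Then:
\begin{enumerate}
\item The spaces $\dot X$ and $\bar X$ are $\delta$-hyperbolic.
\item The projection $\dot X\to\bar X$ is isometric on each ball of radius $\rho/20$ whose
centre is at distance at least $\rho/10$ from the apices.
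\item The non-trivial elements of $K$ move all points of $X$ by at least $\rho/5$.
\item If $X$ is proper, $G$ acts properly and cocompactly, and there are finitely many
orbits of pairs, then $\bar X$ is proper and geodesic, and $G/K$ acts on it properly and
cocompactly.
\end{enumerate}
\end{thm}

In the remainder of this section $\omega\in F'$, and we put
\[
\rho=L^2,\qquad P=e^{L^2},\qquad\Lambda=P^4 .
\]
All implied constants are now absolute. The inequalities between our parameters hold for
large $n$ because
\[
m=e^{o(L)},\qquad e^{O(L)}=P^{o(1)},\qquad P^{O(1)}=n^{o(1)}.
\]

Let $\tilde G$ be a group with a central element $z$ of infinite order, and
$G=\tilde G/\langle z\rangle$. Since $\omega\in F'$, all lifts of a tuple $\ta\in G^r$ give
the same value $\tilde\omega(\ta)\in\tilde G$. If $G$ is torsion-free hyperbolic and the
entries of $\ta$ commute, then they generate a cyclic group, and so $\tilde\omega(\ta)=1$.

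In the next definition, $\PP$ is the set of tuples on which the relation $\tilde\omega=z$
is about to be imposed, and $\PP^+$ is the set of those that have to wait for one more step.

\begin{dfn}
Let $\tilde G$, $z$ and $G$ be as above, let $(G,X)$ be admissible, and let $\PP$ be a
union of finitely many conjugacy classes of non-abelian tuples of $G$. Let $\PP^+$ be the
set of large tuples outside $\PP$ with energy at most $\Lambda e^{3L}$. We say that
$(\tilde G,X,\PP)$ is a {\em stage} if:
\begin{enumerate}
\item[(S1)] If $E(\ta)<L$ and $\ta\notin\PP$, then $\tilde\omega(\ta)\in\{1,z\}$.
\item[(S2)] If $\ta\in\PP$, then $\omega(\ta)$ has stable translation length at least
$\sqrt n$.
\item[(S3)] If $\ta,\tb\in\PP$ and $\ov(Y_\ta,Y_\tb)\ge P$, then $\ta\sim\tb$.
\item[(S4)] If $\ta\in\PP$ and $\tb\in\PP^+$, then $\ov(Y_\tb,Y_\ta)\le m^2E(\tb)+\Lambda$.
\end{enumerate}
\end{dfn}

The centralizer of a non-abelian tuple is trivial. Hence (S3) implies that, for
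$\ta\in\PP$ and $g\in G$,
\begin{equation}
\label{stabilizer}
\ov(Y_\ta,gY_\ta)\ge P\quad\Longrightarrow\quad g\in\langle\omega(\ta)\rangle .
\end{equation}

We now fix a stage and construct the next one. For $\ta\in\PP$, let $Z_\ta$ be the cylinder
of $\omega(\ta)$. Its stabilizer in $G$ is $\langle\omega(\ta)\rangle$, by
(\ref{stabilizer}). By (S2) and (S3), Theorem \ref{SC} applies to the pairs
$(\langle\omega(\ta)\rangle,Z_\ta)$ in the rescaled space $(X,d/\Lambda)$. It gives a group
$\bar G=G/K$, a space $(\bar X,\bar d)$ and an equivariant map $\zeta\colon X\to\bar X$. If
$\PP$ is empty, then $\bar X$ is simply the rescaled space.

Since $\ta\sim\tb$ implies $\tilde\omega(\ta)=\tilde\omega(\tb)$, the theorem also applies
to the action of $\tilde G$ and the pairs $(\langle\tilde\omega(\ta)z^{-1}\rangle,Z_\ta)$.
Let $\tilde K$ be the corresponding normal subgroup. As $z$ acts trivially on $X$, part
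(iii) shows that $\tilde K\cap\langle z\rangle=1$. So $z$ still has infinite order in
$\tilde G/\tilde K$, and the quotient of this group by $\langle z\rangle$ is $\bar G$.

Finally, let $\bar\PP$ be the image of $\PP^+$ in $\bar G^r$. It consists of finitely many
conjugacy classes, since $G$ acts properly and cocompactly. Our goal is the following
result.

\begin{prop}
\label{step}
If $n$ is large enough, independently of the given stage, then
$(\tilde G/\tilde K,\bar X,\bar\PP)$ is a stage.
\end{prop}

We need three lemmas. The letter $d$ always denotes the metric of $X$ before rescaling.

\begin{lem}
\label{lift}
Let $p,q\in X$.
\begin{enumerate}
\item We have $\bar d(\zeta p,\zeta q)\le d(p,q)/\Lambda$. If
$\bar d(\zeta p,\zeta q)<t\le\rho$, then $d(p,kq)\le\Lambda e^t$ for some $k\in K$.
\item The non-trivial elements of $K$ move all points of $X$ by at least $n^{1/3}$.
\item Suppose that some elements of $\bar G$, not all trivial, move a point $y\in\bar X$ by
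less than $t\le\rho/3$. Then there is $o\in X$ with $\bar d(y,\zeta o)<t$ such that these
elements have lifts moving $o$ by at most $\Lambda e^{3t}$.
\item Let $(y_t)$ and $(y_t')$ be finite sequences in $X$, each with consecutive terms at
distance at most $n^{1/4}$. If $\bar d(\zeta y_t,\zeta y'_t)=O(L)$ for all $t$, then there
is a single $k\in K$ such that $d(y_t,ky'_t)\le\Lambda e^{O(L)}$ for all $t$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from (\ref{sinh}). For (ii), apply Theorem \ref{SC}(iii) once more, now
with radius $\rho_0$ and with the metric multiplied by $10\pi\sinh(\rho_0)/\sqrt n$.

For (iii), lift $y$ to $\dot y\in\dot X$, and lift one of the non-trivial elements to
$g\in G$ moving $\dot y$ by less than $t$. If $\dot y$ were at distance at least $t$ from
$X$, then $\dot y$ and $g\dot y$ would lie in the interior of the same cone. Then $g$ would
stabilize its cylinder, and so belong to $K$. Hence there is $o\in X$ with
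$\bar d(y,\zeta o)<t$, and we conclude by (i).

For (iv), part (i) gives a suitable $k_t\in K$ for each $t$. The element $k_t^{-1}k_{t+1}$
moves $y'_t$ by less than $n^{1/3}$, so it is trivial.
\end{proof}

\begin{lem}
\label{admissible}
For a suitable absolute constant $A$, the pair $(\bar G,\bar X)$ is admissible.
\end{lem}

\begin{proof}
A non-trivial finite subgroup of $\bar G$ has an orbit of diameter $O(1)$. By Lemma
\ref{lift}(iii), its elements have lifts that move a common point by $O(\Lambda)$. By Lemma
\ref{lift}(ii), these lifts form a finite subgroup of $G$, which is impossible. So $\bar G$
is torsion-free.

Choose an absolute constant $b'$ such that an isometry moving the ends of a geodesic by at
most $b$ moves all its points by less than $b'$, and put
\[
A=Ce^{3b'}+2b'+1 .
\]
Let $\bar g,\bar h\ne1$ satisfy the hypothesis of $(*)$. Then they move two points at
distance exactly $A$ by less than $b'$. Lemma \ref{lift}(iii) gives corresponding points
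$o_1,o_2\in X$ and, for each $i$, lifts of $\bar g$ and $\bar h$ that move $o_i$ by at most
$\Lambda e^{3b'}$. After replacing $o_2$ with a $K$-translate, we have
$d(o_1,o_2)=O(\Lambda)$. Then the lifts at $o_1$ and at $o_2$ coincide, by Lemma
\ref{lift}(ii). Since
\[
d(o_1,o_2)\ge\Lambda(A-2b')\ge C\Lambda e^{3b'}+A,
\]
the lifts commute by Lemma \ref{commute}.
\end{proof}

The third lemma says that the relators which are waiting survive in the quotient. We write
$\bar\ta$ for the image of a tuple $\ta$.

\begin{lem}
\label{shallow}
Let $\ta\in\PP^+$. Then
\[
d(p,q)\le\Lambda e^{O(L)}\bigl(\bar d(\zeta p,\zeta q)+1\bigr)
\qquad\text{for all $p,q\in Y_\ta$.}
\]
The element $\omega(\bar\ta)$ has stable translation length at least $\sqrt n$, and
$Y_{\bar\ta}$ lies within $O(L)$ of $\zeta(Y_\ta)$.
\end{lem}

\begin{proof}
Join $p$ and $q$ in $\dot X$ by a path $\gamma$ of length at most $\dot d(p,q)+1$. Along
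$\gamma$ we can choose $O(\dot d(p,q)+1)$ points of $X$, starting at $p$ and ending at $q$,
such that consecutive points are at $\dot d$-distance at most $1$ or lie in a common
cylinder. By (\ref{sinh}) and (S4), the projections to $Y_\ta$ of consecutive points are at
distance at most $\Lambda e^{4L}$. Hence
\begin{equation}
\label{qg}
d(p,q)/\Lambda\le D\bigl(\dot d(p,q)+1\bigr),\qquad\text{where $D=e^{O(L)}$.}
\end{equation}

Let $y$ be a point of $\gamma$ at maximal distance, say $t$, from $Y_\ta$ in $\dot X$. Take
the points of $\gamma$ at distance $2t$ on either side of $y$ (or the ends of $\gamma$, if
they are closer), and join them through $Y_\ta$. By (\ref{qg}), we get a path of length
$O(D(t+1))$ that stays at distance $t-O(1)$ from $y$. In a hyperbolic space, such a path has
length at least exponential in $t$ \cite[III.H.1.6]{BH}. Therefore $t=O(L)$.

Thus $\gamma$ stays at distance at least $\rho/2$ from the apices. By Theorem \ref{SC}(ii),
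its image in $\bar X$ is a $(\rho/20)$-local geodesic, up to an additive error $1$. So this
image is a quasi-geodesic with absolute constants. Together with (\ref{qg}), this proves the
inequality in the statement. It also shows that a geodesic from $\zeta p$ to $\zeta q$ lies
within $O(L)$ of $\zeta(Y_\ta)$.

By Proposition \ref{key}(i), the stable translation length of $\omega(\ta)$ is at least $n$.
Hence that of $\omega(\bar\ta)$ is at least $n/(\Lambda e^{O(L)})\ge\sqrt n$. The last
assertion follows by letting $p$ and $q$ tend to the ends of $Y_\ta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
The pair $(\bar G,\bar X)$ is admissible by Lemma \ref{admissible}. Lemma \ref{shallow}
gives (S2), and shows in particular that the tuples of $\bar\PP$ are non-abelian.

\smallskip
{\em Condition} (S1). By Lemma \ref{lift}(iii), a tuple of $\bar G$ of energy less than $L$
lifts to a tuple $\ta$ of energy at most $\Lambda e^{3L}$. If the given tuple is not in
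$\bar\PP$, then $\ta\notin\PP^+$. So either $\ta\in\PP$, or the entries of $\ta$ commute, or
(S1) applies to $\ta$. In each case, the image of $\tilde\omega(\ta)$ in $\tilde G/\tilde K$
is $1$ or $z$.

\smallskip
{\em Condition} (S3). Let $\ta,\tb\in\PP^+$ and $\ov(Y_{\bar\ta},Y_{\bar\tb})\ge P$. Take
points at unit intervals along a segment of $Y_{\bar\ta}$ of length at least $P/2$ that lies
within $O(1)$ of $Y_{\bar\tb}$. By Lemma \ref{shallow}, they are within $O(L)$ of the images
of points $y_t\in Y_\ta$ and $y'_t\in Y_\tb$, and consecutive terms of these two sequences
are at distance at most $\Lambda e^{O(L)}$. Lemma \ref{lift}(iv) gives $k\in K$ with
$d(y_t,ky'_t)\le\Lambda e^{O(L)}$ for all $t$. The first and the last of the $y_t$ are at
distance at least $\Lambda(P/2-O(L))$. So by (H1),
\[
\ov(Y_\ta,kY_\tb)\ge\Lambda P/3\ge m^2\Lambda e^{3L}.
\]
Proposition \ref{key}(iii) yields $\ta\sim k\tb k^{-1}$, and hence $\bar\ta\sim\bar\tb$.

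\smallskip
{\em Condition} (S4). Let $\ta\in\PP^+$, and let $\tb$ be a large tuple of $\bar G$ with
energy $E\le\Lambda e^{3L}$. Assuming that $\ov(Y_\tb,Y_{\bar\ta})>m^2E+\Lambda$, we have to
prove that $\tb\in\bar\PP$. Proposition \ref{key} applies to $\tb$ in $(\bar G,\bar X)$. Let
$h_i$, $p_i$ and $\sigma$ be the corresponding objects, and choose $i_0$ such that $p_{i_0}$
is within $mE$ of the middle of a segment of $Y_\tb$, of length $m^2E+\Lambda-O(1)$, that
runs along $Y_{\bar\ta}$.

Suppose first that $E\ge P^2$. By Proposition \ref{key}(ii), there are $i,j\in[i_0,i_0+7m]$
with $j-i\ge m$ such that $h_i\sigma$ and $h_j\sigma$ lie within $L$ of $Y_\tb$, and hence
within $O(L)$ of $Y_{\bar\ta}$. The element $g=h_jh_i^{-1}$ is non-trivial by Proposition
\ref{key}(i), and
\[
\ov(Y_{\bar\ta},gY_{\bar\ta})\ge E/L-O(L)\ge P .
\]
As (S3) has been proved for $\bar\PP$, we can use (\ref{stabilizer}) to deduce that $g$ is a
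power of $\omega(\bar\ta)$. But $g$ moves $p_i$ by at most $7mE<\sqrt n$, contrary to (S2).

So $E<P^2$. Now all points within $O(PE)$ of $p_{i_0}$ that are within $L$ of $Y_\tb$ are
within $O(L)$ of $Y_{\bar\ta}$, because $\Lambda=P^4$. By Lemma \ref{shallow}, they are
within $O(L)$ of $\zeta(Y_\ta)$. In particular, Proposition \ref{key}(ii) shows that there
is $o\in X$ with $\zeta o$ within $O(L)$ of $\sigma$, and that:
\begin{enumerate}
\item[$(\dagger)$] For each $e$, among any $3m$ consecutive integers in $[i_0,i_0+2P]$ there
is an $i$ such that $h_i\zeta o$ and $h_ib_e\zeta o$ lie within $O(L)$ of $\zeta(Y_\ta)$.
\end{enumerate}

We use this to lift $\tb$ to $G$. Fix $e$, take $i$ as in $(\dagger)$, and let $p,q\in Y_\ta$
have images within $O(L)$ of $h_i\zeta o$ and $h_ib_e\zeta o$. Then
$\bar d(\zeta p,\zeta q)=O(LE)$, so $d(p,q)\le\Lambda Ee^{O(L)}$ by Lemma \ref{shallow}. By
Lemma \ref{lift}(i), the elements $h_i$ and $h_ib_e$ have lifts $g$ and $g'$ that take $o$
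to within $\Lambda e^{O(L)}$ of $p$ and $q$, respectively. Put $c_e=g^{-1}g'$. We have
obtained a lift $\tc$ of $\tb$ whose entries move $o$ by at most
\[
Q=\Lambda Ee^{O(L)} .
\]
It is non-abelian, and $\Lambda E\le E(\tc)\le Q\le\sqrt n$, where the first inequality comes
from Lemma \ref{lift}(i). By Lemma \ref{commute}, the base point of $\tc$ is within $O(Q)$
of $o$.

By $(\dagger)$, there are indices $i_1<\cdots<i_N$, with gaps at most $6m$ and
$i_N-i_1\ge P$, and points $y'_t\in Y_\ta$, such that the points $y_t=h_{i_t}(\tc)o$ satisfy
$\bar d(\zeta y_t,\zeta y'_t)=O(L)$. Consecutive $y_t$ are at distance at most $6mQ$. By
Lemma \ref{shallow}, consecutive $y'_t$ are then at distance at most $n^{o(1)}$. So Lemma
\ref{lift}(iv) gives $k\in K$ such that every $y_t$ is within $\Lambda e^{O(L)}$ of $kY_\ta$.
On the other hand, Proposition \ref{key}(i) shows that every $y_t$ is within $O(mQ)$ of
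$Y_\tc$, and that $d(y_1,y_N)\ge P\Lambda E/L-O(Q)$. Consequently
\[
\ov(kY_\ta,Y_\tc)\ge\frac{P\Lambda E}{2L}\ge m^2\max\{E(\ta),E(\tc)\}.
\]
By Proposition \ref{key}(iii), we get $\tc\sim k\ta k^{-1}$. Thus $\tb$ is conjugate to
$\bar\ta$, and belongs to $\bar\PP$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $G_0$ be the free group on two generators $g_1$ and $g_2$, let $X_0$ be its Cayley tree
with edges of length $L$, and put $\tilde G_0=G_0\times\langle z\rangle$ and
$\PP_0=\emptyset$. The non-trivial elements of $G_0$ move all points by at least $L$, so
$(\tilde G_0,X_0,\PP_0)$ is a stage. Proposition \ref{step} produces stages
$(\tilde G_j,X_j,\PP_j)$ for all $j\ge0$, together with epimorphisms
$\tilde G_j\to\tilde G_{j+1}$. Let $G$ be the direct limit. The central element $z$ has
infinite order in every $\tilde G_j$, and so also in $G$.

Take any tuple of $G_0$. By Lemma \ref{lift}(i), its energy is divided by at least $\Lambda$
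at each step, so it is less than $L$ at some stage $j$. Either its value in $\tilde G_j$ is
$1$ or $z$, by (S1), or it belongs to $\PP_j$ and its value in $\tilde G_{j+1}$ is $z$.
Hence $G_\omega\subseteq\{1,z\}$. The tuple $(g_1,g_2,1,\ldots,1)$ belongs to $\PP_0^+$, so
its value in $\tilde G_2$ is $z$. This proves (i), and shows that $g_1$ and $g_2$ generate
$G$.

The group $G/\langle z\rangle$ is the direct limit of the torsion-free hyperbolic groups
$G_j=\tilde G_j/\langle z\rangle$. If it were abelian, then some $G_j$ would be abelian, and
hence cyclic. Then $G$ would be abelian, contrary to (i). Three properties of the groups
$G_j$ pass to the limit: there is no torsion, commutation is transitive on non-trivial
elements, and $[u,u^g]=1$ implies $[u,g]=1$. By the first, a non-trivial virtually soluble
subgroup has a non-trivial abelian normal subgroup. By the other two, it is then abelian.
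This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{generic}, the strings that are non-typical or shorter than $n_0$ form a
negligible set. By Lemma \ref{transfer}, Theorem B applies to almost all commutator words
$\omega$. In the resulting group, $|G_\omega|=2$ and $\omega(G)$ is infinite cyclic.
\end{proof}

\section{Appendix: Residually finite groups}

A word $\omega$ is {\em boundedly concise} in a class of groups if, for $G$ in the class with
$G_\omega$ finite, the order of $\omega(G)$ is bounded in terms of $\omega$ and $|G_\omega|$.
The following complement to Theorem A is a quick consequence of known results.

\begin{thm}
Almost all commutator words are boundedly concise in the class of residually finite groups.
\end{thm}

\begin{proof}
By a theorem of Groves \cite{Gro}, if $\omega\notin F''(F')^p$ for all primes $p$, then every
finitely generated metabelian group with the law $\omega$ is virtually nilpotent. Detomi,
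Morigi and Shumyatsky \cite[Theorem 1.2]{DMS} proved that words with the latter property are
boundedly concise in residually finite groups. A string traces a $1$-chain in the standard
Cayley graph of $\Z^r$, and this chain vanishes modulo $p$ if the string represents an
element of $F''(F')^p$. By Lemma \ref{transfer}, it suffices to show that the strings whose
chain vanishes modulo some prime form a negligible set. For strings of length $n$, only the
primes $p\le n$ have to be considered.

Divide a random string of length $n$ into consecutive pairs of letters, and call a pair
{\em special} if it is $x_1x_2$ or $x_2x_1$. Outside a negligible set, there are at least
$n/8r^2$ special pairs. After each visit to a point of $\Z^r$, the walk avoids that point for
the next $n$ steps with probability at least a constant multiple of $n^{-1/2}$. So, outside a
negligible set, no point is visited more than $n^{2/3}$ times at the beginning of a pair.
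Then the special pairs begin at $t\ge n^{1/3}/8r^2$ different points.

Now condition on everything except the order of the letters within the special pairs. This
fixes the points where the pairs begin. Reversing a special pair changes the chain by the
boundary of the unit square at that point in the directions $x_1$ and $x_2$, and these
boundaries are linearly independent modulo $p$. Hence the chain vanishes modulo $p$ with
conditional probability at most $2^{-t}$. Summing over $p\le n$ completes the proof.
\end{proof}

\end{document}
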